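# Testing identities with nested exponentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time test for whether a circuit built from field operations and the exponential function computes zero. Exponentials may be nested to any depth, whereas earlier provable tests allow a single layer. The test rejects every non-identity with high probability, unconditionally. It accepts every identity under Schanuel's conjecture, a proof of which was recently announced. The conjecture is not needed for a large class of circuits, including deep sigmoid and softmax networks with symbolic weights. We also place the equational theory of exponential rings in coRP, obtain a black-box test for nested exponentials, and show that adding $\pi$ or the real logarithm makes the problem hard.

## 1 Introduction

We study *identity testing* for circuits with exponentials: given a circuit with gates $+,-,\times,\div$ and $\exp$, decide whether it computes the zero function. Without exponentials, evaluation at a random point modulo a random prime solves the problem in polynomial time (Zippel, 1979; Schwartz, 1980; Ibarra and Moran, 1983). With exponentials, there are symbolic decision procedures, which need Schanuel's conjecture to handle constants and come with no polynomial time bound (Caviness and Prelle, 1978; Risch, 1979; Richardson, 1997).

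Attempts to carry random evaluation over to exponentials go back to Martin (1971) and Gonnet (1984). Li and Wu (2026) analysed such a test for circuits with at most one exponential on each path, and Malavolta and Rosen (2026) improved its error bound. Both bounds are stated in terms of the expanded form $\sum_j f_j\exp(g_j/h_j)$, with polynomials $f_j,g_j,h_j$. To our knowledge, no polynomial-time test was known for general circuits with even two layers of exponentials.

Nesting arises in several settings. In computer algebra, a zero test is needed before every division by an expression. In logic, it amounts to deciding which equations follow from the laws of exponentiation. In compilers for neural networks, it certifies that an optimized program agrees with the original (Wu et al., 2025; Driscoll et al., 2026), and two consecutive softmax layers already nest exponentials.

We first explain why the standard approaches fall short and show that two natural extensions of the problem are hard (Proposition 3.2). We then introduce the rectification test and prove our main result, that it runs in polynomial time and is correct at every depth (Theorem 4.6). Schanuel's conjecture enters in a single step (Proposition 4.5). OpenAI (2026) has announced a proof of the conjecture. Since that proof is recent and we have not checked it, we keep the dependence explicit. Finally, we apply the analysis to exponential rings (Corollary 5.1) and to black-box testing (Theorem 5.2), and discuss what remains open.

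## 2 Exponential circuits and their relations

This section sets up notation. The results that we quote are stated in Appendix A.

**Definition 2.1 (Exponential circuit).** An *exponential circuit* $C$ of size $s$ in the variables $\mathbf x=(x_1,\dots,x_n)$, $n\le s$, is a sequence of $s$ gates. Each gate is an input from $\{1,\mathrm i,x_1,\dots,x_n\}$, or has the form $u+v$, $u-v$, $uv$, $u/v$ or $\exp(u)$ for earlier gates $u,v$. The last gate is the output. The circuit is a *formula* if each gate is used at most once as an operand.

Integers written in binary can be built with linear overhead. Since $\mathrm i=\sqrt{-1}$ is available, so are $\sin$ and $\cos$.

To interpret $C$, start with $U=\mathbb C^n$ and evaluate the gates in order. At a division $u/v$, require that $v$ is not identically zero, and remove its zeros from $U$. We call $C$ *well-defined* if all these requirements hold. The final set $U$ is then open, dense and connected, and each gate $u$ computes a holomorphic function $f_u$ on $U$.

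**Definition 2.2 (Identity).** A well-defined circuit is an *identity* if its output vanishes on $U$.

For circuits without $\mathrm i$, the identity theorem shows that this is equivalent to vanishing on the real domain $U\cap\mathbb R^n$. The case $n=0$ is the zero problem for exponential constants.

Number the exponential gates $1,\dots,m$, and let $a_j$ be the function computed by the argument of gate $j$. The *depth* of gate $j$ is the largest number of exponential gates on a path ending in it. Let $J_\ell$ be the set of exponential gates of depth at most $\ell$, so that $J_0=\varnothing$. The largest depth $d$ is the depth of $C$. The *relation lattice* is
$$
\Lambda:=\{\mathbf c\in\mathbb Z^m: c_1a_1+\dots+c_ma_m=0\text{ on }U\}.
$$
We regard $\mathbb Z^{J}$ as a subgroup of $\mathbb Z^m$ by padding with zeros.

Introduce a variable $z_j$ for each exponential gate, and assign to each gate $u$ a pair $(N_u,D_u)$ of polynomials in $\mathbb Z[\mathrm i][\mathbf x,\mathbf z]$. An input $u$ receives $(u,1)$, and exponential gate $j$ receives $(z_j,1)$. The gates $u\pm v$, $uv$ and $u/v$ receive, respectively,
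$$
(N_uD_v\pm N_vD_u,\ D_uD_v),\qquad (N_uN_v,\ D_uD_v),\qquad (N_uD_v,\ D_uN_v).
$$
For a polynomial $P$, write $P^*:=P(\mathbf x,e^{a_1},\dots,e^{a_m})$. By induction, $D_u^*$ has no zero on $U$ and $f_u=N_u^*/D_u^*$. Thus $C$ is an identity if and only if $N_{\mathrm{out}}^*=0$. We write $(N_{(j)},D_{(j)})$ for the pair assigned to the argument of exponential gate $j$. For $j\in J_\ell$, it involves $z_k$ only for $k\in J_{\ell-1}$.

**Example 2.3 (An identity of depth two).** The circuit $\exp(e^xe^y)-\exp(e^{x+y})$ has the arguments $x$, $y$, $x+y$, $e^xe^y$ and $e^{x+y}$, and $N_{\mathrm{out}}=z_4-z_5$. Its relation lattice is generated by $a_1+a_2=a_3$ and $a_4=a_5$. The second relation holds because of the first.

## 3 The identity testing problem

We ask for the guarantee that is available for polynomials.

**Definition 3.1 (Tester).** A *tester* for a class of well-defined circuits is a randomized algorithm that runs in time polynomial in $s$. On circuits in the class, it returns `true` with probability one for every identity, and `false` with probability at least $2/3$ otherwise.

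Polynomial identity testing does not directly give a tester. Treating the $z_j$ as independent variables rejects Example 2.3. Evaluating in $\mathbb F_p$ fails because this field has no non-trivial exponential: a homomorphism $E:\mathbb F_p\to\mathbb F_p^*$ satisfies $E(a)=E(a)^p=E(pa)=1$.

Symbolic and numerical methods meet other obstacles. With $k$ squarings, $1+e^x$ turns into a sum of $2^k+1$ terms. Likewise, $2$ turns into $M=2^{2^k}$, and the relation between the arguments of $e^x$ and $e^{Mx}$ takes exponentially many bits to write down. Numerical tests need a lower bound on non-zero values. Such bounds were conjectured (Richardson, 2001), but van der Hoeven (2006) refuted their linear and polynomial forms.

### 3.1 The limits of efficient testing

The gates in Definition 2.1 cannot be extended freely. The following consequences of known hardness results are proved in Appendix B.1.

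**Proposition 3.2 (Hard extensions).**

1. If $\pi$ is allowed as an input, identity testing is NP-hard under polynomial-time Turing reductions, even with no variables and one exponential gate.
2. If the real logarithm is allowed as a gate, it is coNP-hard to decide whether a circuit without $\mathrm i$ vanishes wherever it is defined on $\mathbb R^n$.

Neither extension therefore has a tester unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

## 4 A rectification-based tester

### 4.1 Rectification procedure

Our strategy is to preserve only the relations that the circuit can detect. Set
$$
\Delta:=s2^s,\qquad \beta:=12s^3,
$$
and call an integer vector $\mathbf c$ *short* if $\|\mathbf c\|_\infty\le\Delta$. Two monomials of degree at most $\Delta$ can only be matched by a short relation. Moreover, checking a relation among the arguments involves a polynomial of degree at most $\Delta$, whatever its coefficients. The same threshold therefore serves at every depth.

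Short relations can be transferred from a prime field to the integers. We prove the following in Appendix B.2.

**Lemma 4.1 (Rectification).** Let $q>2^\beta$ be prime and $\mathbf A\in\mathbb F_q^k$, with $1\le k\le s$. In deterministic polynomial time, one can compute $r\in\mathbb F_q^*$ and $\boldsymbol\nu\in\mathbb Z^k$ with
$$
\boldsymbol\nu\equiv r\mathbf A\pmod q,\qquad \|\boldsymbol\nu\|_\infty\le 2^sq^{1-1/s}.
$$
For every short $\mathbf c$, we then have $\mathbf c\cdot\mathbf A=0$ in $\mathbb F_q$ if and only if $\mathbf c\cdot\boldsymbol\nu=0$ in $\mathbb Z$.

The lemma is an algorithmic form of a known principle (Bilu et al., 1998). Rescaling exponents in this way is standard for sparse polynomials (Canetti et al., 2000; Kelley, 2016). Bi et al. (2016) carry it out with lattice algorithms, and Li and Wu (2026) use it in their error analysis. Our contribution is to apply it to the gates of a circuit, once per layer, as a substitute for the missing exponential on $\mathbb F_p$.

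For $1\le\ell\le d$ and $j\in J_\ell$, clear denominators by setting
$$
Q_{\ell,j}:=N_{(j)}\prod_{k\in J_\ell\setminus\{j\}}D_{(k)}.
$$
We write $\eta^{\boldsymbol\nu}$ for the vector with entries $\eta^{\nu_j}$.

**Definition 4.2 (Rectification test).** Given $C$, proceed as follows.

1. Draw a uniform prime $p\equiv1\pmod4$ in $(2^\beta,2^{\beta+1}]$, and find $\iota\in\mathbb F_p$ with $\iota^2=-1$. Polynomials are evaluated in $\mathbb F_p$ with $\mathrm i\mapsto\iota$. Let $\boldsymbol\nu^{(0)}$ be the empty vector.
2. For $\ell=1,\dots,d$, draw fresh uniform $\boldsymbol\xi\in\mathbb F_p^n$ and $\eta\in\mathbb F_p^*$. Compute
$$
A_j:=Q_{\ell,j}\big(\boldsymbol\xi,\eta^{\boldsymbol\nu^{(\ell-1)}}\big),\qquad j\in J_\ell,
$$
and obtain $\boldsymbol\nu^{(\ell)}\in\mathbb Z^{J_\ell}$ from $\mathbf A$ by Lemma 4.1.
3. Draw fresh $\boldsymbol\xi$ and $\eta$ once more. Return `true` if $N_{\mathrm{out}}(\boldsymbol\xi,\eta^{\boldsymbol\nu^{(d)}})=0$, and `false` otherwise.

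If sampling does not succeed within the budget given in Appendix B.4, return `true`.

**Example 4.3 (Rectification with a small prime).** Take the circuit of Example 2.3 and, for illustration, $p=101$. If the first round draws $\boldsymbol\xi=(68,69)$, then $\mathbf A=(68,69,36)$, and the multiplier $r=3$ gives $\boldsymbol\nu^{(1)}=(2,5,7)$. The second round uses $(z_1,z_2,z_3)=(\eta^2,\eta^5,\eta^7)$, so $A_4=A_5=\eta^7$. Hence $\nu_4^{(2)}=\nu_5^{(2)}$, and the output $z_4-z_5$ evaluates to zero.

The vector $(2,5,7)$ also satisfies the spurious relation $5\nu_1=2\nu_2$. Spurious relations always exist here, but for $p>2^\beta$ they are unlikely to be short.

### 4.2 Correctness at every depth

For the test to accept all identities, linear relations among the arguments must be the only source of cancellation among the exponentials.

**Assumption 4.4 (Independence of exponentials).** The functions $e^b$, indexed by the elements $b$ of the group $\mathbb Za_1+\dots+\mathbb Za_m$, are linearly independent over $\mathbb Z[\mathrm i][\mathbf x]$.

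**Proposition 4.5 (Sufficient conditions for independence).** A well-defined circuit satisfies Assumption 4.4 if either of the following holds:

- (a) every constant function in $\mathbb Qa_1+\dots+\mathbb Qa_m$ is an algebraic number;
- (b) Schanuel's conjecture is true.

This is a variant of classical structure theorems (Caviness and Prelle, 1978; Risch, 1979; Macintyre, 1991). We derive the form we need from the theorem of Ax (1971) in Appendix B.3.

Condition (a) holds at depth one, where all $a_j$ lie in $\mathbb Q(\mathrm i)(\mathbf x)$. It also holds whenever all arguments take algebraic values at some point of $U$. This covers the usual circuits for networks with any number of sigmoid, tanh and softmax layers, provided that the weights and biases are among the variables, since all arguments then vanish at the origin.

**Theorem 4.6 (Polynomial-time identity testing).** The rectification test runs in time polynomial in $s$. For every well-defined circuit $C$:

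1. if $C$ is not an identity, the test returns `false` with probability at least $2/3$;
2. if $C$ is an identity and satisfies Assumption 4.4, the test always returns `true`.

In particular, it is a tester for the circuits satisfying condition (a) and, under Schanuel's conjecture, for all well-defined exponential circuits.

We prove the theorem in Appendix B.4 by two inductions over the rounds. The first shows that $\boldsymbol\nu^{(\ell)}$ satisfies every short relation among the arguments in $J_\ell$. The second shows that, with high probability, it satisfies no other short relation.

Well-definedness need not be promised. Testing the divisors in order, with enough repetitions, finds the first one that is identically zero, if there is one. Under Schanuel's conjecture, the set of well-defined identities is therefore in BPP.

## 5 Exponential rings and black-box testing

An *exponential ring* is a commutative ring with unit and a map $E$ satisfying $E(0)=1$ and $E(a+b)=E(a)E(b)$. Which equations follow from these axioms can be decided by computing normal forms in the free exponential ring (van den Dries, 1984), but these can have exponential length. The rectification test avoids them. We prove the following in Appendix B.5, without any conjecture.

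**Corollary 5.1 (Equational theory of exponential rings).** Deciding whether two circuits over $1,+,-,\times,E$ agree in all exponential rings is in coRP.

The rectification test inspects intermediate values. The test of Li and Wu (2026) only runs the circuit, using one prime inside the exponents and another outside. Our analysis extends this kind of test to nested exponentials.

Let $C$ be a circuit without $\mathrm i$. A *chain* is a sequence of primes $p_0,\dots,p_d$ with $p_0>2^\beta$ and $p_{\ell-1}\mid p_\ell-1$. The *chain test* makes passes $\ell=0,\dots,d$:

- Pass $\ell$ evaluates over $\mathbb F_{p_\ell}$, at a fresh uniform input, all gates that involve only exponential gates in $J_\ell$.
- For $\ell\ge1$, it draws a uniform $\omega_\ell$ from the subgroup of order $p_{\ell-1}$ in $\mathbb F_{p_\ell}^*$. Gate $j\in J_\ell$ receives the value $\omega_\ell^{A_j}$, where $A_j$ is the value of its argument in pass $\ell-1$.

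The test returns `true` if a division by zero occurs or the final output is zero, and `false` otherwise.

**Theorem 5.2 (Black-box testing).** For each well-defined circuit $C$ without $\mathrm i$, there is a set $\mathcal E$ of at most $2^{7s^2}$ primes such that the following holds for every chain avoiding $\mathcal E$. If $C$ is not an identity, the chain test returns `true` with probability at most $2^{-3s^2}$. If $C$ is an identity satisfying Assumption 4.4, it always returns `true`. If $C$ is a formula, every chain avoids $\mathcal E$.

The proof is in Appendix B.6. By Linnik's theorem, there are chains of primes with $2^{O(d)}s^3$ bits, which is polynomial for $d=O(\log s)$.

## 6 Discussion and outlook

Nested exponentials admit the same kind of test as polynomials, with polynomial running time and one-sided error. A deterministic version would in particular derandomize polynomial identity testing for general circuits. We have not optimized the bit length $12s^3$, which is too large for direct use in compilers.

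Two questions remain open. The first is whether there is a black-box test with polynomial bit length at every depth. For formulas, chains of polynomial bit length would suffice. The second concerns logarithms and radicals near a fixed base point. The reduction in Proposition 3.2(2) uses sign changes across the real domain, so it does not exclude a tester for circuits over formal power series with gates $\log(1+u)$ and $\sqrt{1+u}$.

## Appendix A Preliminaries

### A.1 Transcendence

**Theorem A.1 (Ax, 1971, Theorem 3).** Let $K$ be a field of characteristic zero with derivations $\partial_1,\dots,\partial_n$ and common field of constants $K_0$. Let $y_1,\dots,y_k\in K$ be $\mathbb Q$-linearly independent modulo $K_0$. Suppose that $g_1,\dots,g_k\in K^*$ satisfy $\partial_lg_j=g_j\,\partial_ly_j$ for all $j,l$. Then
$$
\operatorname{trdeg}_{K_0}K_0(\mathbf y,\mathbf g)\ge k+\operatorname{rank}(\partial_ly_j).
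$$

*Schanuel's conjecture* states that
$$
\operatorname{trdeg}_{\mathbb Q}\mathbb Q(w_1,\dots,w_k,e^{w_1},\dots,e^{w_k})\ge k
$$
for all $\mathbb Q$-linearly independent $w_1,\dots,w_k\in\mathbb C$. For algebraic $w_j$, this is the Lindemann–Weierstrass theorem (Baker, 1975, Theorem 1.4).

### A.2 Algorithms and primes

We use the following standard facts.

- A non-zero polynomial of total degree at most $\Delta$ over $\mathbb F_p$ vanishes at a uniform point with probability at most $\Delta/p$ (Zippel, 1979; Schwartz, 1980).
- Given a basis of a full-rank lattice $L\subseteq\mathbb Z^k$, the LLL algorithm finds in polynomial time a non-zero vector of Euclidean length at most $2^{(k-1)/4}(\det L)^{1/k}$ (Lenstra et al., 1982).
- Primality is decidable in polynomial time (Agrawal et al., 2004).
- For large $\beta$, the interval $(2^\beta,2^{\beta+1}]$ contains at least $2^\beta/(2\beta)$ primes congruent to $1$ modulo $4$, by the prime number theorem for progressions.
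- For $q\ge2$, the least prime congruent to $1$ modulo $q$ is at most $q^{O(1)}$ (Linnik, 1944).

## Appendix B Proofs

### B.1 Proof of Proposition 3.2

For the first part, let $q\ge2$ and positive integers $g_j,h_j$ be given in binary. It is NP-hard to decide whether $B=\prod_j(q^{g_j}-1)$ divides $A=\prod_j(q^{h_j}-1)$ (Plaisted, 1978; Garey and Johnson, 1979, problem AN5). Repeated squaring gives circuits of polynomial size for $A$ and $B$. The circuit $\exp(2\pi\mathrm iA/B)-1$ is an identity if and only if $B\mid A$.

For the second part, it is coNP-hard to decide whether an integer matrix $M$ is copositive, that is, whether $\mathbf y^\top M\mathbf y\ge0$ for all $\mathbf y\ge0$ (Murty and Kabadi, 1987). By homogeneity, this holds if and only if $P:=1+\sum_{j,k}M_{jk}x_j^2x_k^2$ is non-negative on $\mathbb R^n$. The circuit $\exp(\log(P^2)/2)-P$ is defined where $P\ne0$ and equals $|P|-P$ there. It therefore vanishes on its domain if and only if $M$ is copositive. ∎

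### B.2 Proof of Lemma 4.1

If $\mathbf A=0$, take $r=1$ and $\boldsymbol\nu=0$. Otherwise, after reordering and rescaling, assume $A_1=1$, and lift $\mathbf A$ to an integer vector with first entry $1$. This lift and $q\mathbf e_2,\dots,q\mathbf e_k$ form a basis of the lattice of integer vectors congruent to a multiple of $\mathbf A$. The lattice has determinant $q^{k-1}$. The LLL algorithm thus finds a non-zero $\boldsymbol\nu\equiv r\mathbf A$ with
$$
\|\boldsymbol\nu\|_\infty\le2^{(k-1)/4}q^{1-1/k}\le2^sq^{1-1/s}.
$$
Since $q^{1/s}>2^{12s^2}>s\Delta2^s$, we have $s\Delta\|\boldsymbol\nu\|_\infty<q$. In particular $\boldsymbol\nu\notin q\mathbb Z^k$, so $r\ne0$. For short $\mathbf c$, the integer $\mathbf c\cdot\boldsymbol\nu$ has absolute value less than $q$ and is congruent to $r\,\mathbf c\cdot\mathbf A$. This gives the equivalence. ∎

### B.3 Proof of Proposition 4.5

Let $W:=\mathbb Qa_1+\dots+\mathbb Qa_m$. Choose a $\mathbb Q$-basis $w_1,\dots,w_k$ of the constant functions in $W$, and extend it by $b_1,\dots,b_h$ to a basis of $W$. After dividing the basis by a positive integer, each $a_j$ is an integer combination of its elements. Each $e^{a_j}$ is then a Laurent monomial in $e^{\mathbf w}$ and $e^{\mathbf b}$. Since $a_j=N_{(j)}^*/D_{(j)}^*$, it follows that
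$$
W\subseteq\mathbb Q(\mathrm i)(\mathbf x,e^{\mathbf b},e^{\mathbf w}).\tag{B.1}
$$
We proceed in three steps.

**(i) The functions $\mathbf x,e^{\mathbf b}$ are algebraically independent over $\mathbb C$.** If $n=0$, then $h=0$ and there is nothing to prove. Otherwise, choose $\lambda\in\mathbb C^*$ such that $b_1,\dots,b_h,\lambda x_1,\dots,\lambda x_n$ are $\mathbb Q$-linearly independent modulo constants. This is possible because the $b_j$ are independent modulo constants, so each non-zero rational coefficient vector excludes at most one $\lambda$.

Apply Theorem A.1 to these $h+n$ functions and their exponentials, in the field of meromorphic functions on the connected set $U$. Their Jacobian has rank $n$, so
$$
\operatorname{trdeg}_{\mathbb C}\mathbb C(\mathbf b,\mathbf x,e^{\mathbf b},e^{\lambda\mathbf x})\ge h+2n.
$$
By (B.1), this field is generated over $\mathbb C$ by the $h+2n$ functions $\mathbf x,e^{\mathbf b},e^{\lambda\mathbf x}$. They are therefore algebraically independent.

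**(ii) The numbers $e^{\mathbf w}$ are algebraically independent over $\mathbb Q(\mathrm i)$.** Under (a), this is the Lindemann–Weierstrass theorem. Under (b), put $F:=\mathbb Q(\mathrm i,e^{\mathbf w})$. By (B.1), for each $j$ there are polynomials $G\neq0$ and $H$ over $F$ with $w_jG(\mathbf x,e^{\mathbf b})=H(\mathbf x,e^{\mathbf b})$. By (i), we may compare coefficients, which gives $w_j\in F$. Schanuel's conjecture now yields $\operatorname{trdeg}_{\mathbb Q}F\ge k$, as required.

**(iii) Conclusion.** By (i) and (ii), the elements $\mathbf x,e^{\mathbf b},e^{\mathbf w}$ are algebraically independent over $\mathbb Q(\mathrm i)$. The exponentials of distinct elements of $\mathbb Za_1+\dots+\mathbb Za_m$ are distinct Laurent monomials in $e^{\mathbf b}$ and $e^{\mathbf w}$. They are thus linearly independent over $\mathbb Z[\mathrm i][\mathbf x]$. ∎

### B.4 Proof of Theorem 4.6

The proof has four steps. We (i) fix a family of polynomials and a set of exceptional primes, (ii) analyse one evaluation, (iii) induct over the rounds, and (iv) account for sampling and running time.

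**(i) Test polynomials.** For $1\le\ell\le d$ and short $\mathbf c\in\mathbb Z^{J_\ell}$, let $P_{\ell,\mathbf c}:=\sum_jc_jQ_{\ell,j}$. This polynomial involves $z_k$ only for $k\in J_{\ell-1}$. Since $P_{\ell,\mathbf c}^*=(\sum_jc_ja_j)\prod_{k\in J_\ell}D_{(k)}^*$, we have
$$
P_{\ell,\mathbf c}^*=0\iff\mathbf c\in\Lambda.\tag{B.2}
$$
Let $\mathcal P$ be the family of all $P_{\ell,\mathbf c}$ and all $N_u$. As $\Delta\le2^{2s-1}$, it has at most $s(2\Delta+1)^s+s\le2^{4s^2}$ members.

Write $\|P\|$ for the sum of the absolute values of the coefficients of $P$. At each gate, the largest degree of a numerator or denominator at most doubles, and a bound $B$ on their norms grows at most to $2B^2$. Hence all $N_u$ and $D_u$ have degree at most $2^s$ and norm at most $2^{2^s}$. Every $P\in\mathcal P$ therefore satisfies
$$
\deg P\le\Delta,\qquad\|P\|\le s\Delta2^\Delta\le2^{2\Delta}.
$$

Write $P=\sum_{\boldsymbol\alpha}P_{\boldsymbol\alpha}(\mathbf x)\mathbf z^{\boldsymbol\alpha}$. For a coset $\gamma\in\mathbb Z^m/\Lambda$, put $P_\gamma:=\sum_{\boldsymbol\alpha\in\gamma}P_{\boldsymbol\alpha}$, and let $a_\gamma:=\sum_j\alpha_ja_j$ for any $\boldsymbol\alpha\in\gamma$. The functions $a_\gamma$ are pairwise distinct, and
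$$
P^*=\sum_\gamma P_\gamma(\mathbf x)\,e^{a_\gamma}.\tag{B.3}
$$
If $P^*\ne0$, some $P_\gamma$ is non-zero. For each such $P\in\mathcal P$, fix such a coset and a non-zero coefficient $\kappa_P\in\mathbb Z[\mathrm i]$ of $P_\gamma$. Let $\mathcal E$ be the set of primes dividing one of the positive integers $|\kappa_P|^2\le2^{4\Delta}$. This set does not depend on the random choices of the test, and
$$
|\mathcal E|\le4\Delta\,2^{4s^2}\le2^{7s^2}.
$$

**(ii) One evaluation.** Call $\boldsymbol\nu\in\mathbb Z^J$ *consistent* if $\mathbf c\cdot\boldsymbol\nu=0$ for all short $\mathbf c\in\mathbb Z^J\cap\Lambda$. Call it *separating* if $\mathbf c\cdot\boldsymbol\nu\ne0$ for all short $\mathbf c\in\mathbb Z^J\setminus\Lambda$. Let $P\in\mathcal P$ involve $z_j$ only for $j\in J$. The difference of any two exponent vectors $\boldsymbol\alpha$ occurring in $P$ is short.

*Claim 1. If Assumption 4.4 holds, $P^*=0$ and $\boldsymbol\nu$ is consistent, then the Laurent polynomial $P(\mathbf x,t^{\boldsymbol\nu})$ is zero.*

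By (B.3) and the assumption, every $P_\gamma$ is zero. By consistency, all exponents $\boldsymbol\alpha$ of $P$ in one coset $\gamma$ have the same value $\boldsymbol\alpha\cdot\boldsymbol\nu$. Their terms thus sum to $P_\gamma$ times a power of $t$, which proves the claim.

*Claim 2. Let $p\ge q>2^\beta$ be primes with $p\notin\mathcal E$, and let $S\subseteq\mathbb F_p^*$ have at least $q-1$ elements. Suppose that $P^*\ne0$, that $\boldsymbol\nu$ is separating, and that $\|\boldsymbol\nu\|_\infty\le2^sq^{1-1/s}$. For independent uniform $\boldsymbol\xi\in\mathbb F_p^n$ and $\eta\in S$,*
$$
\mathbb P\big(P(\boldsymbol\xi,\eta^{\boldsymbol\nu})=0\big)\le2^{-7s^2}.
$$

Let $\kappa_P$ be the coefficient of $\mathbf x^{\boldsymbol\mu}$ in $P_\gamma$, and let $g(t)$ be the coefficient of $\mathbf x^{\boldsymbol\mu}$ in $P(\mathbf x,t^{\boldsymbol\nu})$. Since $\boldsymbol\nu$ is separating, an exponent of $P$ inside $\gamma$ and one outside $\gamma$ never give the same power of $t$. The coefficients of $g$ at the powers arising from $\gamma$ therefore sum to $\kappa_P$. The image of $\kappa_P$ in $\mathbb F_p$ is non-zero, because $p\nmid\kappa_P\overline{\kappa_P}$. Hence $g$ is non-zero over $\mathbb F_p$.

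The exponents of $g$ have absolute value at most $\Delta\|\boldsymbol\nu\|_\infty$, so $g$ has at most $2\Delta\|\boldsymbol\nu\|_\infty$ roots in $\mathbb F_p^*$. If $g(\eta)\ne0$, then $P(\mathbf x,\eta^{\boldsymbol\nu})$ is a non-zero polynomial of degree at most $\Delta$. The probability in the claim is thus at most
$$
\frac{2\Delta\,2^sq^{1-1/s}}{q-1}+\frac\Delta p\le5\Delta\,2^sq^{-1/s}\le2^{3s+2-12s^2}\le2^{-7s^2}.
$$

**(iii) Induction over the rounds.** In round $\ell$, Lemma 4.1 gives, for all short $\mathbf c\in\mathbb Z^{J_\ell}$,
$$
\mathbf c\cdot\boldsymbol\nu^{(\ell)}=0\iff P_{\ell,\mathbf c}\big(\boldsymbol\xi,\eta^{\boldsymbol\nu^{(\ell-1)}}\big)=0.\tag{B.4}
$$
The empty vector $\boldsymbol\nu^{(0)}$ is both consistent and separating.

Suppose that $C$ is an identity satisfying Assumption 4.4. If $\boldsymbol\nu^{(\ell-1)}$ is consistent, then so is $\boldsymbol\nu^{(\ell)}$, by (B.2), Claim 1 and (B.4). Hence $\boldsymbol\nu^{(d)}$ is consistent for all random choices. Claim 1, applied to $N_{\mathrm{out}}$, shows that the test returns `true`.

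Suppose instead that $C$ is not an identity and $p\notin\mathcal E$. Condition on the rounds before $\ell$, and assume that $\boldsymbol\nu^{(\ell-1)}$ is separating. The pair $(\boldsymbol\xi,\eta)$ is fresh, so Claim 2 applies with $q=p$ and $S=\mathbb F_p^*$. By (B.2) and (B.4), each short $\mathbf c\in\mathbb Z^{J_\ell}\setminus\Lambda$ satisfies $\mathbf c\cdot\boldsymbol\nu^{(\ell)}=0$ with probability at most $2^{-7s^2}$. If none does, $\boldsymbol\nu^{(\ell)}$ is separating. If $\boldsymbol\nu^{(d)}$ is separating, the same bound applies to the vanishing of $N_{\mathrm{out}}$ in the last step. A union bound over $\mathcal P$ shows that the test returns `true` with probability at most $2^{4s^2}2^{-7s^2}=2^{-3s^2}$.

**(iv) Sampling and running time.** By padding $C$ with unused gates, we may assume that $s$ exceeds a suitable absolute constant.

To find $p$, draw $8\beta$ uniform integers from $(2^\beta,2^{\beta+1}]$ and keep the first prime congruent to $1$ modulo $4$. This fails with probability at most $e^{-4}$. The resulting prime is uniform, so it lies in $\mathcal E$ with probability at most $2\beta\,2^{7s^2-\beta}$. To find $\iota$, try $y^{(p-1)/4}$ for five uniform $y\in\mathbb F_p^*$. Every quadratic non-residue succeeds, so this fails with probability $2^{-5}$. Uniform field elements are drawn by rejection sampling, cut off after polynomially many attempts so that the total failure probability is at most $1/10$.

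A non-identity is therefore accepted with probability at most
$$
e^{-4}+2^{-5}+\tfrac1{10}+2\beta\,2^{7s^2-\beta}+2^{-3s^2}<\tfrac13.
$$

There are at most $s$ rounds. Each evaluates the pairs $(N_u,D_u)$ gate by gate in $\mathbb F_p$, without expanding them, and runs the LLL algorithm once in dimension at most $s$. The field elements, exponents and lattice bases have entries of $O(s^3)$ bits. The running time is thus polynomial in $s$. The last statement of the theorem follows from Proposition 4.5. ∎

### B.5 Proof of Corollary 5.1

We recall the construction of the free exponential ring (van den Dries, 1984). Put $R_0=M_0:=\mathbb Z[\mathbf x]$. Let $R_{k+1}$ be the group ring over $R_k$ of the additive group $M_k$, with basis symbols $[a]$ for $a\in M_k$. Let $M_{k+1}$ be the $R_k$-span of the $[a]$ with $a\ne0$. Then $R_k=M_0\oplus\dots\oplus M_k$. On $R:=\bigcup_kR_k$, define $E(\sum_kb_k):=\prod_k[b_k]$, where $b_k\in M_k$. This makes $R$ an exponential ring.

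By induction, the elements $E(b)$, $b\in R_k$, form a basis of $R_{k+1}$ over $\mathbb Z[\mathbf x]$. The $E(b)$, $b\in R$, are therefore linearly independent over $\mathbb Z[\mathbf x]$.

Let $(R',E')$ be any exponential ring. An assignment of $\mathbf x$ defines a homomorphism $\varphi:R_0\to R'$. It extends from $R_k$ to $R_{k+1}$ by $[a]\mapsto E'(\varphi(a))$, and the resulting map on $R$ commutes with the exponentials. Two circuits thus agree in all exponential rings if and only if their difference $C$ evaluates to zero in $R$.

Now define $a_j$, $\Lambda$ and $P^*$ by evaluating $C$ in $R$. All $D_u$ equal $1$, so (B.2) and (B.3) hold, and the value of $C$ is $N_{\mathrm{out}}^*$. The independence above takes the place of Assumption 4.4. Appendix B.4 uses no other property of the interpretation, so the rectification test decides the problem with one-sided error. ∎

### B.6 Proof of Theorem 5.2

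We use $\mathcal P$, $\mathcal E$ and the two claims from Appendix B.4. Rectification now appears only in the analysis.

Suppose that pass $\ell\ge1$ is reached without a division by zero. Put $q:=p_{\ell-1}$, and let $S$ be the subgroup of order $q$ in $\mathbb F_{p_\ell}^*$. Apply Lemma 4.1 to the argument values $\mathbf A\in\mathbb F_q^{J_\ell}$ from pass $\ell-1$, obtaining $r$ and $\boldsymbol\nu^{(\ell)}$. Define $\eta\in S$ by $\eta^r=\omega_\ell$. Given the earlier passes, $\eta$ is uniform on $S$, and exponential gate $j$ receives the value $\eta^{\nu_j^{(\ell)}}$. For $\ell=0$, take the empty vector, $q=p_0$ and $S=\mathbb F_{p_0}^*$.

Let $\boldsymbol\xi$ be the input of pass $\ell$. Until a division by zero occurs, each evaluated gate $u$ has the value $N_u/D_u$ at $(\boldsymbol\xi,\eta^{\boldsymbol\nu^{(\ell)}})$, with non-zero denominator. A division by $v$ thus fails exactly when $N_v$ vanishes at this point. If $\ell<d$ and the pass completes, the vector of argument values for $J_{\ell+1}$ is a non-zero scalar multiple of $(Q_{\ell+1,j}(\boldsymbol\xi,\eta^{\boldsymbol\nu^{(\ell)}}))_j$. Hence (B.4) holds for $\boldsymbol\nu^{(\ell+1)}$.

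If $C$ is an identity satisfying Assumption 4.4, then either a division by zero occurs, or all $\boldsymbol\nu^{(\ell)}$ are consistent and the output is zero by Claim 1. In both cases the test returns `true`.

If $C$ is not an identity, we repeat the union bound of step (iii) and add the events that a divisor vanishes. Each divisor $v$ has $N_v^*\ne0$, because $C$ is well-defined, so Claim 2 applies to these events too. There are $d+1\le s$ passes, and hence at most $s(2\Delta+1)^s+s^2\le2^{4s^2}$ events in total. The test returns `true` with probability at most $2^{-3s^2}$.

Finally, let $C$ be a formula, and put $B_u:=2\max(\|N_u\|,\|D_u\|)$. Inputs and exponential gates have $B_u=2$, and a binary gate $w$ with operands $u,v$ has $B_w\le B_uB_v$. Since no gate is used twice, $B_u\le2^s$ for all $u$. Every $P\in\mathcal P$ then satisfies $\|P\|\le s\Delta2^{s^2}\le2^{4s^2}$. All primes in $\mathcal E$ are therefore at most $2^{8s^2}<2^\beta$, so every chain avoids $\mathcal E$. ∎
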